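\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\ii}{\mathbf i}
\newcommand{\bil}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Algebraic Frobenius manifolds without an Euler vector field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider algebraic solutions of the Darboux--Egorov system, which describes semisimple Frobenius manifolds with no homogeneity condition. We prove that every irreducible algebraic solution of dimension at least five is a finite dressing of a homogeneous one, and we classify these solutions by sequences of roots of finite Coxeter groups. Those with an algebraic deformed flat frame correspond to primitive conjugacy classes of Weyl groups. The bound is sharp: a nodal cubic gives irreducible algebraic solutions of dimensions three and four which do not arise in this way.
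\end{abstract}

\tableofcontents

\section{Introduction}

A Frobenius manifold carries a flat metric $\eta$ and a commutative associative product of vector fields with a flat unity. In flat coordinates, the structure constants are the third derivatives of a potential, and associativity is expressed by the WDVV equations \cite{D1}. Usually one also asks for an Euler vector field, which makes the potential quasihomogeneous. We do not make this assumption.

Near a semisimple point there are canonical coordinates $u_1,\dots,u_n$, in which the vector fields $\partial_i=\partial/\partial u_i$ are orthogonal idempotents and $\eta=\sum\psi_i^2du_i^2$. The rotation coefficients $\gamma_{ij}=\partial_j\psi_i/\psi_j$, $i\neq j$, satisfy the Darboux--Egorov system
\begin{equation}\label{DE}
\gamma_{ij}=\gamma_{ji},\qquad \partial_k\gamma_{ij}=\gamma_{ik}\gamma_{kj}\quad(i,j,k\text{ distinct}),\qquad \sum_k\partial_k\gamma_{ij}=0 .
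\end{equation}
This is the symmetric $n$-wave system. It also describes Egorov orthogonal coordinates in flat space. Put $\Gamma=(\gamma_{ij})$, with zero diagonal, and $U=\mathrm{diag}(u_i)$. Then \eqref{DE} is the compatibility condition of
\begin{equation}\label{Lax}
dy=(z\,dU+\omega)\,y,\qquad \omega=[\Gamma,dU].
\end{equation}
Conversely, a solution $\Gamma$ of \eqref{DE} and a solution $\psi$ of \eqref{Lax} at $z=0$ with nonzero components define a Frobenius manifold. Different choices of $\psi$ are related by Legendre transformations \cite{D1}. From now on, a \emph{solution} of dimension $n$ is a germ of a solution of \eqref{DE}. It is \emph{algebraic} if the $\gamma_{ij}$ are algebraic functions of $u$. This is the case whenever the potential and the canonical coordinates are algebraic in the flat coordinates.

An Euler vector field makes $\Gamma$ \emph{homogeneous}, i.e., $\Gamma(\rho u)=\rho^{-1}\Gamma(u)$. Then \eqref{DE} reduces to a finite dimensional isomonodromy system, which is a case of Painlev\'e VI for $n=3$. Much is known about algebraic structures in this setting. Hertling proved that the semisimple polynomial ones with positive degrees are Dubrovin's structures on orbit spaces of Coxeter groups \cite{Her}. Dubrovin conjectured that the irreducible algebraic ones with positive degrees correspond to primitive conjugacy classes. Dubrovin and Mazzocco classified the nonresonant algebraic solutions for $n=3$ \cite{DM}, and finite braid orbits of constant Stokes matrices were studied in \cite{Ste,Mic}. After a first example by Pavlyk \cite{Pav}, Dinar used classical $W$-algebras to construct an algebraic Frobenius manifold for every regular cuspidal class of a Weyl group \cite{Din}.

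Without homogeneity, the general solution of \eqref{DE} depends on $n(n-1)/2$ arbitrary functions of one variable, and there is no differential equation in $z$. Nonhomogeneous solutions were constructed from the twisted loop group in \cite{vdL,AvdL}, but we know of no classification of the algebraic ones. We will show that, from dimension five on, algebraicity alone leads to isomonodromy and to finite Coxeter groups.

To state the result we need the symmetries of \eqref{DE} (cf.\ \cite{vdL,CKS}). A \emph{dressing} from $\Gamma$ to $\Gamma'$ is a matrix
\begin{equation}\label{dress}
T=T_0+T_1z^{-1}+\dots+T_mz^{-m},\qquad T(-z)^tT(z)=1,
\end{equation}
with coefficients holomorphic in $u$, which maps solutions of \eqref{Lax} for $\Gamma$ to those for $\Gamma'$. Then $T_0$ is a diagonal matrix of signs. For example, when $\psi^t\psi=0$, Dubrovin's inversion symmetry is the dressing $1-\psi\psi^t/(zt)$, where $dt=\sum\psi_i^2du_i$. Two solutions are \emph{equivalent} if they are related by a dressing after analytic continuation and a translation and permutation of the $u_i$. A solution is \emph{irreducible} if it is not equivalent to a direct sum, i.e., to a block diagonal solution.

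A \emph{root sequence} is a sequence $\alpha=(\alpha_1,\dots,\alpha_n)$ of vectors of squared length $2$, spanning a Euclidean space of some dimension $r$, whose reflections $\rho_i$ generate a finite irreducible group $W$. We take it up to isometries, changes of signs and the Hurwitz moves $(\alpha_i,\alpha_{i+1})\mapsto(\rho_i\alpha_{i+1},\alpha_i)$. Let $w=\rho_1\cdots\rho_n$ and $f=\dim\ker(w-1)$. We say that $\alpha$ has \emph{genus zero} if $n=r+f$.

\begin{theorem}\label{main}
Every algebraic solution of \eqref{DE} is equivalent to a direct sum of irreducible algebraic solutions. Every irreducible algebraic solution of dimension $n\geq5$ is equivalent to a homogeneous one. More precisely, a root sequence $\alpha$ of genus zero defines a homogeneous algebraic solution $\Gamma_\alpha$, and for $n\geq 5$ the map $\alpha\mapsto\Gamma_\alpha$ is a bijection between root sequences of genus zero and length $n$ and equivalence classes of irreducible algebraic solutions of dimension $n$.
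\end{theorem}

A \emph{deformed flat frame} is a fundamental solution $\Theta=\sum_{k\geq0}\Theta_k(u)z^k$ of \eqref{Lax}. We call it algebraic if all $\Theta_k$ are algebraic. A conjugacy class in a Coxeter group of rank $r$ is \emph{primitive} if it contains a product of $r$ reflections which generate the group. The correspondence expected by Dubrovin now takes the following form, with no assumption on homogeneity or degrees.

\begin{theorem}\label{prim}
For $n\geq5$, equivalence classes of irreducible solutions with an algebraic deformed flat frame are in bijection with isomorphism classes of pairs $(W,[w])$, where $W$ is an irreducible Weyl group of rank $n$ and $[w]$ is a primitive conjugacy class. All Frobenius manifolds defined by these solutions have algebraic potentials.
\end{theorem}

For $n=2$, any function $\gamma_{12}(u_1-u_2)$ is a solution. The next two dimensions are also true exceptions.

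\begin{theorem}\label{sharp}
For $n=3$ and $n=4$ there are irreducible algebraic solutions which are not equivalent to any homogeneous algebraic solution.
\end{theorem}

Let us describe the main steps. We restrict \eqref{Lax} to rays going to infinity in the space of the $u_i$ and keep $z$ as a parameter. For an algebraic solution this gives a Stokes matrix $S(z)$ whose entries are entire functions of a root of $z$. The braid group acts on such matrices by mutations twisted by $z\mapsto e^{\pi\ii}z$, and the orbit of $S(z)$ is finite. The core of the article is the following algebraic statement. Its terms are defined in section \ref{sec:mut}.

\begin{theorem}\label{core}
Let $S(z)$ be the Gram matrix of a finite connected exceptional sequence of length $n\geq5$.
\begin{enumerate}
\item The matrix $S(0)$ is connected, and $S(0)+S(0)^t$ is the Gram matrix of a root sequence.
\item If this root sequence has genus zero, then $S(z)$ is a rescaling of $S(0)$.
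\end{enumerate}
\end{theorem}

We then show that the genus is zero for any algebraic solution, that the rescaling is a translation of the $u_i$, and that $S(z)$ determines the solution up to a dressing.

The article is organized as follows. Section 2 contains preliminaries on dressings and mutations. Theorem \ref{core} is proved in section 3. In section 4 we construct the Stokes matrix at infinity. In section 5 we construct $\Gamma_\alpha$, prove theorems \ref{main} and \ref{prim}, and give the examples for theorem \ref{sharp}.

\section{Preliminaries}

\subsection{Dressings}

A dressing is computed by linear algebra from a deformed flat frame.

\begin{lemma}\label{rational}
Let $T$ be a dressing from $\Gamma$ to $\Gamma'$, and let $\Theta,\Theta'$ be deformed flat frames. Then the entries of each $T_k$ and each $\Theta'_k$ are rational functions of the entries of finitely many $\Theta_l$.
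\end{lemma}
\begin{proof}
The Laurent series $g=\Theta^{-1}T^{-1}\Theta'$ does not depend on $u$. Let $\tilde T$ be a polynomial in $z^{-1}$ of degree at most $m$, with constant term $T_0$, such that $\tilde T\Theta g$ has no pole at $z=0$. Then $\tilde TT^{-1}$ has no pole at $0$ and equals $1$ at $\infty$, so $\tilde T=T$. Thus $T$ is the unique solution of a finite linear system, and $\Theta'=T\Theta g$.
\end{proof}

\subsection{Exceptional sequences and mutations}\label{sec:mut}

Let $R=\C[[z^{1/N}]]$ and let $\tau$ be the automorphism $z^\kappa\mapsto e^{\pi\ii\kappa}z^\kappa$. A bar denotes the value at $z=0$, and the \emph{order} of a series is its least exponent. Consider a free $R$-module with a biadditive form satisfying $\bil{ax}{by}=\tau(a)b\bil xy$. A sequence $(e_1,\dots,e_n)$ is \emph{exceptional} if its Gram matrix $S=(s_{ij})$, $s_{ij}=\bil{e_i}{e_j}$, is upper triangular with unit diagonal. With $s=s_{i,i+1}$, the \emph{mutations}
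\begin{equation}\label{mut}
\sigma_i:(e_i,e_{i+1})\mapsto(e_{i+1}-se_i,\;e_i),\qquad
\sigma_i^{-1}:(e_i,e_{i+1})\mapsto(e_{i+1},\;e_i-\tau^{-1}(s)e_{i+1})
\end{equation}
define an action of the braid group, as in the bilinear case \cite{Bon}. The \emph{orbit} of a sequence is generated by mutations and changes of signs. The sequence, or its Gram matrix, is \emph{finite} if only finitely many Gram matrices occur in its orbit. A \emph{rescaling} is a change $e_i\mapsto d_ie_i$ with $d_i\tau(d_i)=1$. It multiplies $s_{ij}$ by $d_j/d_i$ and preserves finiteness.

By \eqref{mut}, two neighbours can be exchanged by altering either one of them. Hence any chosen members can be made consecutive without being altered. In particular, subsequences of a finite sequence are finite.

Two members are \emph{joined} if the entry between them is nonzero. This defines a graph, and the sequence is \emph{connected} if the graph is. The components of the graph of $\bar S$ are called \emph{blocks}. Mutations preserve components and blocks, if the members are followed through the exchanges.

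Let $(g_0,g_1)$ be neighbours and $s=\bil{g_0}{g_1}$. Put $s_k=\tau^{-k}(s)$ and define $g_k$, $k\in\Z$, by $g_{k-1}+g_{k+1}=s_kg_k$. Then $\bil{g_k}{g_{k+1}}=s_k$, and up to signs the pairs $(g_k,g_{k+1})$ are the images of $(g_0,g_1)$ under the powers of its mutation $\sigma$. For another member $h$, put $x_k=\bil h{g_k}$ if $h$ is on the left, and $x_k=\tau^{-1}\bil{g_k}h$ if $h$ is on the right. In both cases
\begin{equation}\label{rec}
x_{k-1}+x_{k+1}=s_kx_k .
\end{equation}
If the sequence is finite, then $x_k$ is periodic in $k$. We also have $\sigma^2(g_0,g_1)=(-g_{-2},-g_{-1})$, so that
\begin{equation}\label{square}
\sigma^2:\qquad s\mapsto\tau^2(s),\qquad x_1\mapsto x_1'=x_1-sx_0,\qquad x_0\mapsto x_0+\tau(s)x_1' .
\end{equation}

\section{Finite exceptional sequences}

In this section we prove theorem \ref{core}.

\subsection{Constant sequences}

Let $S$ be constant. We regard the form as a bilinear form on $\C^n$ and put $G=S+S^t$. The reflections in $e_1,\dots,e_n$ with respect to $G$ have the product $\hat w=-S^{-1}S^t$. The next theorem is due to Stefanov \cite{Ste}; see \cite{Mic} for definite $G$. We include a short proof. It uses the transfer, a familiar device for finite index subgroups of mapping class groups (cf.\ \cite{Put}).

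\begin{theorem}\label{const}
If $S$ is constant, finite and connected, and $n\geq3$, then $G$ is the Gram matrix of a root sequence.
\end{theorem}
\begin{proof}
For any two members, \eqref{rec} has a nonzero periodic solution. Hence each $s_{ij}$, $i<j$, equals $\zeta+\zeta^{-1}$ for a root of unity $\zeta$. It suffices to prove that $G\geq0$. Indeed, the same then holds for all Galois conjugates. Modulo the radical, the reflections preserve a lattice over a ring of algebraic integers with a totally positive definite form, so they generate a finite group.

Suppose $G$ is not semidefinite, and pass to a minimal subsequence with this property. Then $G$ is nondegenerate with exactly one negative eigenvalue. The operator $\hat w$ preserves each half of the light cone and has no fixed vector. So it has an eigenvector in the closed cone with a positive eigenvalue $\lambda\neq1$. The eigenspace $\ell$ is isotropic, hence a line.

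Let $B$ be the pure braid group and $B'$ the stabilizer of $S$ in $B$, which has finite index. An element $b\in B'$ moves the sequence by an isometry of $S$. This isometry commutes with $\hat w$. Let $\chi(b)$ be the logarithm of the modulus of its eigenvalue on $\ell$, and let $\tilde\chi:B\to\mathbb R$ be the transfer of the homomorphism $\chi$. Thus $\tilde\chi(b)$ is a sum of values of $\chi$ on conjugates of powers of $b$.

A power of $\sigma_i^2$, applied to any sequence of the orbit, acts by a linear map whose eigenvalues are roots of unity. The conjugates of the $\sigma_i^2$ generate $B$, so $\tilde\chi=0$. On the other hand, the full twist is central and acts by $-\hat w$. Hence $\tilde\chi$ takes the value $[B:B']\log\lambda\neq0$ on it, a contradiction.
\end{proof}

We use two published facts. First, a linearly dependent root sequence can be brought by Hurwitz moves to one whose first two roots agree up to sign (\cite[Corollary 1.4]{LR} with \cite[Lemma 3]{Car}). Second, each of the five orbits of linearly independent root sequences of length three contains a sequence with two orthogonal roots \cite[Section 1.3]{DM}. Consequently the orbit of a finite connected constant triple contains a triple with
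\begin{equation}\label{normal}
s_{12}s_{23}\neq0,\qquad\text{and either}\quad s_{13}=0\quad\text{or}\quad s_{12}=2,\ s_{13}=s_{23}.
\end{equation}

Let $\N$ be the radical of $G$. A \emph{null difference} is a vector $d=g_1-g_0$, where $g_0,g_1$ are neighbours in a sequence of the orbit and $\bil{g_0}{g_1}=2$.

\begin{lemma}\label{radical}
Suppose $G$ is the Gram matrix of a root sequence $\alpha$.
\begin{enumerate}
\item $\N$ is spanned by null differences. For each null difference $d$, some pure braid acts on the sequence by the transvection $A_d:x\mapsto x-4\bil xd\, d$.
\item $\alpha$ has genus zero if and only if $\bil\N\N=0$. In this case $n\leq2r$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\N\neq0$, the first fact above gives a null difference $g_1-g_0$. Remove $g_1$ and use induction. For such a pair $g_k=g_0+kd$ and $\bil{g_k}d=1$, while $\bil hd=0$ for the other members $h$. So $\sigma^4$ acts by $A_d$. Mutations commute with isometries, so a conjugate of $\sigma^4$ acts in the same way on the original sequence.

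The operator $\hat w-1=-S^{-1}G$ has kernel $\N$ and image $\N^\perp$, the orthogonal for $\bil\cdot\cdot$. Hence $f=\dim(\N\cap\N^\perp)$, while $n-r=\dim\N$. This proves (2).
\end{proof}

\subsection{Connectedness of the limit}

We return to sequences over $R$.

\begin{lemma}\label{half}
Let $(e_1,e_2,e_3)$ be finite and connected. Suppose $s_{12}\neq0$ has order $\kappa>0$ and $2\kappa\in\Z$. Then $\kappa\notin\Z$, and $s_{23}/s_{13}$ is a unit with value $\pm\ii$ at $z=0$. Moreover $\bar S=1$.
\end{lemma}
\begin{proof}
Consider \eqref{rec} for $s=s_{12}=cz^\kappa+\cdots$, and put $p=e^{\pi\ii\kappa}$. Write the solution with $x_0=1$, $x_1=0$ as $x_{2l}=(-1)^la_l$, $x_{2l+1}=(-1)^lb_l$. Then
\[
a_{l+1}=a_l-s_{2l+1}b_l,\qquad b_{l+1}=b_l+s_{2l+2}a_{l+1}.
\]
If $p^2=1$, the coefficient of $z^\kappa$ in $b_l$ is $lc$. If $p^2=-1$, it is $0$ for even $l$ and $-c$ for odd $l$, so the coefficient of $z^{2\kappa}$ in $a_{2l}$ is $lpc^2$. In both cases the solution is not periodic.

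Therefore the periodic solutions form a line over the fraction field of $R$, spanned by the solution $x_k$ given by $e_3$. The sequence $\tau(x_{k+1})$ is again a periodic solution, so it is proportional to $x_k$. It follows that no $x_k$ vanishes and that $x_{k+1}/x_k=\tau^{-k}(\varrho)$ for some $\varrho$. By periodicity, $\varrho$ is a unit, and $\varrho=\bar\varrho\, e^\phi$ where $\phi$ has no terms with even integer exponents. Equation \eqref{rec} gives $s=\varrho+1/\tau(\varrho)$. Hence $\bar\varrho^{\,2}=-1$ and
\[
s\,\tau(\varrho)=1-e^{\phi+\tau(\phi)} .
\]
The series $\phi+\tau(\phi)$ has no integer exponents, so $\kappa\notin\Z$. Finally $s_{23}/s_{13}=\tau(\varrho)$. If these two entries had order zero, then $\bar S$ would be connected and not real, contrary to theorem \ref{const}.
\end{proof}

A third member can always be moved to the right of two given ones. So in any finite connected sequence of length at least three, an entry of positive order $\kappa\in\frac12\Z$ has $\kappa\notin\Z$, and it joins two blocks of size one.

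\begin{lemma}\label{small}
In a finite connected triple with $\bar S=1$, all three entries are nonzero and their orders lie in $\frac12+\Z$.
\end{lemma}
\begin{proof}
We first claim that if two entries have finite orders $\kappa,\kappa'$, and the third has order greater than $|\kappa-\kappa'|$, then $\kappa+\kappa'\in\Z$. After at most one mutation the two entries are $s_{12}=az^\kappa+\cdots$ and $s_{23}=bz^{\kappa'}+\cdots$. Let $c$ be the coefficient of $z^{\kappa+\kappa'}$ in $s_{13}$, and put $q=e^{2\pi\ii\kappa}$, $q'=e^{2\pi\ii\kappa'}$. By \eqref{square}, the braids $\sigma_1^2$ and $\sigma_2^2$ preserve the assumptions and act on $\nu=c/(ab)$ by
\[
\nu\mapsto \nu/q+1,\qquad \nu\mapsto(\nu-1)/q' .
\]
The barycentre of the finite orbit of $\nu$ is a common fixed point. This forces $qq'=1$ and proves the claim.

Apply the claim to the two entries of least order, placed as above. Both $s_{13}$ and $s_{13}-s_{12}s_{23}$ occur as entries in the orbit. By lemma \ref{half}, neither has the integer order $\kappa+\kappa'$. Hence $s_{13}$ has order less than $\kappa+\kappa'$. Now the claim applies to any two of the three entries. So all orders lie in $\frac12\Z$, and they are not integers by lemma \ref{half}.
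\end{proof}

\begin{proposition}\label{four}
A finite connected sequence of length four has no block of size one.
\end{proposition}
\begin{proof}
Suppose first that $\bar S=1$. By lemma \ref{small}, the graph is complete and all orders lie in $\frac12+\Z$. By lemma \ref{half}, the ratios $s_{24}/s_{14}$, $s_{34}/s_{24}$ and $s_{34}/s_{14}$ all equal $\pm\ii$ at $z=0$. This is impossible, since the third is the product of the first two.

In the remaining cases there are at most two blocks of size one. By the two lemmas,
\begin{equation}\label{forbid}
\text{no sequence of the orbit contains a connected triple with }\bar S=1 .
\end{equation}

Suppose the blocks are $\{g_0,g_1\}$, $\{h\}$, $\{h'\}$, with $g_0,g_1$ neighbours. A nonzero solution of \eqref{rec} vanishes for at most one of three consecutive values of $k$. So for some $k$, each of $h,h'$ which is joined to the first block is joined to $g_k$. Then $g_k,h,h'$ contradict \eqref{forbid}.

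Suppose the blocks are $\{e_1,e_2,e_3\}$ and $\{h\}$. We may assume that the limit of the first block has the form \eqref{normal}. Let $\kappa$ be the least order of the entries between $h$ and the $e_i$, and let $a_i$ be their coefficients of $z^\kappa$. Put $p=e^{\pi\ii\kappa}$ and $q=p^2$. By lemma \ref{half}, $q\neq\pm1$.

We can move $h$ past $e_i$ by altering $e_i$. This preserves the limit of the block and only multiplies $a_i$ by a root of unity. When $h$ directly follows $e_i$, the square of their mutation multiplies $a_i$ by $q$ and adds a nonzero multiple of $a_i$ to each $a_j$ for which $e_j$ is joined to $e_i$ in the limit. Thus we can arrange that $a_2\neq0$. In the order $(e_1,e_2,h,e_3)$, formula \eqref{square} gives
\[
\sigma_2^2:(a_1,a_2,a_3)\mapsto(a_1-\bar s_{12}a_2,\;qa_2,\;a_3-p\bar s_{23}a_2),
\]
where $\bar s_{ij}$ is the limit entry between $e_i$ and $e_j$. If $\bar s_{13}=0$, apply this map zero, one and two times. Each of $a_1,a_3$ takes three distinct values, so at some step both are nonzero. Then $e_1,h,e_3$ contradict \eqref{forbid}. If $\bar s_{12}=2$, periodicity in \eqref{rec} for the pair $(e_1,e_2)$ gives $a_1=a_2$, both before and after the map. Hence $q=-1$, a contradiction.
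\end{proof}

\begin{proof}[Proof of theorem \ref{core}(1)]
Suppose there are several blocks. Choose a spanning tree of the graph of $S$ which contains a spanning tree of each block. Remove an edge between two blocks. One of the two remaining trees has at least three vertices. Take a subtree of it with three vertices which contains an end of the removed edge, and add the other end. We get a connected subsequence of length four with a block of size one. This contradicts proposition \ref{four}. So $\bar S$ is connected, and theorem \ref{const} applies.
\end{proof}

\subsection{Rigidity}

Fix a finite connected constant matrix $S$ with $n\geq3$, and a root of unity $p$. Mutations make sense over $\C[\epsilon]/(\epsilon^2)$ with $\tau(\epsilon)=p\epsilon$. Let $\F$ be the set of strictly upper triangular matrices $X$ such that $S+\epsilon X$ is finite. The stabilizer of $S$ acts linearly on the matrices $X$, and $\F$ consists of the vectors with finite orbit. So $\F$ is a vector space on which the stabilizer acts through a finite group. We fix an invariant Hermitian inner product on it. Mutations identify the spaces $\F$ along the orbit, and restriction to a subsequence preserves finiteness. A pair of members $e_i,e_j$ is called \emph{rigid} if $X_{ij}=0$ for all $X\in\F$.

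Put $\theta=2+p+p^{-1}$. For neighbours $e_i,e_{i+1}$ with $s=s_{i,i+1}$, define a matrix $\delta=\delta^{(i)}$ by $\delta_{i,i+1}=(p-1)(\theta-s^2)$ and
\begin{equation}\label{delta}
\begin{aligned}
\delta_{ji}&=(1+p)s_{j,i+1}-s\,s_{ji}, & \delta_{j,i+1}&=s\,s_{j,i+1}-(1+p^{-1})s_{ji} && (j<i),\\
\delta_{ij}&=p(1+p)s_{i+1,j}-ps\,s_{ij},\quad & \delta_{i+1,j}&=ps\,s_{i+1,j}-(1+p)s_{ij} && (j>i+1).
\end{aligned}
\end{equation}
Its other entries are zero. For any pair of members, $m$ denotes the order in $W$ of the product of their reflections.

\begin{lemma}\label{twist}
Consider the pair $e_i,e_{i+1}$.
\begin{enumerate}
\item If $p=1$ or $\theta=s^2$, the pair is rigid.
\item If the pair is not rigid and $p^m\neq1$, then $\delta\in\F$, and $\delta$ is orthogonal to all $X\in\F$ with $X_{i,i+1}=0$. For $p\neq\pm1$ and $m\leq4$, the condition $p^m\neq1$ can be omitted.
\item If $s=2$ and $p\neq1$, then $X_{ij}-X_{i+1,j}=\frac{p}{p-1}s_{ij}X_{i,i+1}$ for all $X\in\F$ and $j>i+1$.
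\end{enumerate}
\end{lemma}
\begin{proof}
Let $X\in\F$, and let $x_k+\epsilon\xi_k$ be the periodic solution of \eqref{rec} given by another member. Then
\begin{equation}\label{lin}
\xi_{k-1}+\xi_{k+1}-s\xi_k=X_{i,i+1}\,p^{-k}x_k .
\end{equation}
The sequence $x_k$ is real, and it is nonzero for some member. If $p=1$, multiply \eqref{lin} by $x_k$ and sum over a period. We get $X_{i,i+1}=0$. If $p\neq1$ and $\theta=s^2$, then $s=\zeta+\zeta^{-1}$ with $\zeta^2=p$, and $x_k$ is a combination of $\zeta^k$ and $\zeta^{-k}$ with nonzero coefficients. Multiplying by $\zeta^k$ and summing gives the same conclusion. This proves (1).

For the rest we may assume $\delta_{i,i+1}\neq0$. Substitution shows that $\xi_k=p^{-k}(px_{k+1}-x_{k-1})$ solves \eqref{lin} when $X_{i,i+1}=\delta_{i,i+1}$. Its values at $k=0,1$ give \eqref{delta}. Write $X=\lambda\delta+X'$ with $X'_{i,i+1}=0$. The sequences $\xi_k$ of $X'$ are periodic solutions of the homogeneous equation. For $s=2$ they are constant, which is (3).

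The braid $\sigma_i^m$, followed by a suitable change of signs, fixes $S$ and $X'$ and multiplies $\delta$ by $p^m$. Since it acts unitarily on $\F$, we get (2). Finally, if $p\neq\pm1$, $m\leq4$ and $p^m=1$, then $\theta=s^2$ and the pair is rigid.
\end{proof}

When (2) applies to the pairs at $i$ and $j$, the angle between the two vectors satisfies
\begin{equation}\label{angle}
\cos^2\angle(\delta^{(i)},\delta^{(j)})=
\frac{\delta^{(i)}_{j,j+1}\,\delta^{(j)}_{i,i+1}}{\delta^{(i)}_{i,i+1}\,\delta^{(j)}_{j,j+1}} .
\end{equation}
In the next three lemmas we assume $p\neq\pm1$.

\begin{lemma}\label{spread}
Let $e,e',e''$ be three members, with $e'$ joined to $e''$. If the pair $e,e'$ is rigid and the pair $e,e''$ has $m\leq4$, then the pair $e,e''$ is rigid. In particular, if all pairs have $m\leq4$ and one pair is rigid, then $\F=0$.
\end{lemma}
\begin{proof}
Make the three members consecutive, and number them $1,2,3$. If $e$ is not in the middle, exchange it with the middle member by altering the latter. This does not affect rigidity or $m$ for the two pairs. Now $s_{13}$ and $s_{12}s_{23}$ are real and not both zero. Since $p$ is not real,
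\[
\delta^{(1)}_{23}=ps_{12}s_{23}-(1+p)s_{13}\neq0,\qquad \delta^{(2)}_{12}=(1+p)s_{13}-s_{12}s_{23}\neq0 .
\]
If the pair $e,e''$ were not rigid, its vector $\delta$ would lie in $\F$, and the pair $e,e'$ would not be rigid. For the last statement, note that in a connected graph any pair of vertices can be moved to any other pair by sliding one vertex at a time along an edge.
\end{proof}

\begin{lemma}\label{A4}
If $n=4$ and $W$ has type $A_4$, then $\F=0$.
\end{lemma}
\begin{proof}
The factorizations of a $5$-cycle into four transpositions form one Hurwitz orbit. So we may take $s_{13}=s_{23}=s_{24}=1$ and $s_{12}=s_{14}=s_{34}=0$. Suppose $\F\neq0$. By lemma \ref{spread} no pair is rigid, so $\delta^{(1)},\delta^{(2)},\delta^{(3)}\in\F$. Their entries at the places $13,24,14$ are
\[
p(1+p)\,(1,0,1),\qquad (1,-p,0),\qquad -(1+p^{-1})\,(0,1,1).
\]
Hence they are linearly independent. By \eqref{angle}, $\delta^{(1)}$ is orthogonal to $\delta^{(3)}$, and the squared cosine of the angle of $\delta^{(2)}$ with each of them is $1/((4-\theta)(\theta-1))$. Bessel's inequality gives $(4-\theta)(\theta-1)>2$, i.e., $2<\theta<3$.

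As $S$ is rational, the same holds for all Galois conjugates of $p$. So all conjugates of the algebraic integer $\theta-2$ lie in $(0,1)$, which is impossible.
\end{proof}

\begin{lemma}\label{double}
If $n=3$, $s_{12}=2$, and the pair $e_2,e_3$ has $m\in\{3,4,5\}$, then $\F=0$.
\end{lemma}
\begin{proof}
Put $c=s_{13}=s_{23}$. By lemmas \ref{spread} and \ref{twist}(3), it suffices to show that the pair $e_2,e_3$ is rigid for one such triple in the orbit.

Suppose $m=5$ and $p^5=1$. Label the reflections by $\Z/5$, so that a mutation is $(a,b)\mapsto(2a-b,a)$. Applying $\sigma_2^2$ and then $\sigma_1^3$ takes $(0,0,1)$ to $(1,4,4)$, which is in the orbit of $(4,4,1)$. So both possible values of $c^2$ occur in the orbit. One of them is $\theta$, and lemma \ref{twist}(1) applies.

In the other cases, suppose the pair is not rigid. Then $\delta^{(2)}\in\F$. Its entries at $12,13,23$ are
\[
(p-1)c,\qquad c^2-2(1+p^{-1}),\qquad (p-1)(\theta-c^2).
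\]
Lemma \ref{twist}(3) becomes $(1+p)(1+p^2)=0$, so $\theta=2$. The first entry is nonzero, so $\delta^{(1)}\in\F$ too. By \eqref{angle}, the squared cosine of their angle is $c^2/(2c^2-4)$. This does not lie in $[0,1]$ for $0<c^2<4$.
\end{proof}

\begin{proposition}\label{first}
Suppose $n\geq5$ and $S$ comes from a root sequence of genus zero. If $p\neq-1$, then $\F=0$. If $p=-1$, every $X\in\F$ has the form
\begin{equation}\label{gauge}
X_{ij}=(a_j-a_i)s_{ij}.
\end{equation}
\end{proposition}
\begin{proof}
The case $p=1$ is lemma \ref{twist}(1).

\emph{The case $p=-1$.} Here $\theta=0$, so $X_{ij}=0$ whenever $s_{ij}=0$. The form \eqref{gauge} is an infinitesimal rescaling, so it is preserved by mutations. Among all subsequences of sequences in the orbit, take a shortest one on which $X$ does not have this form. Its graph is a cycle without chords. Its length is not three, by \eqref{normal} and lemma \ref{twist}(3). Exchanging neighbours which are not joined, we make the ends $e,e'$ of some edge neighbours. Subtracting a matrix \eqref{gauge}, we may assume that $X$ is supported on one edge disjoint from $e,e'$. Now mutate this pair and keep only the new vector. We obtain a shorter cycle on which $X$ is supported on one edge, contrary to minimality.

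\emph{The case $p\neq\pm1$ and $n=r$.} All pairs have $m\leq4$. A connected subsequence of length five generates a group of type $A_5$, $B_5$ or $D_5$. It contains four members which generate a group of type $A_4$. Indeed, in type $A_5$ we remove a leaf from the tree of transpositions. In the other types we choose a spanning tree among the images of the reflections in the symmetric group on five letters. Lemmas \ref{A4} and \ref{spread} give $\F=0$.

\emph{The case $p\neq\pm1$ and $n>r$.} We have $r\geq3$ by lemma \ref{radical}, so all pairs have $m\leq5$. Take any sequence of the orbit with neighbours $e,e'$ such that $\bil e{e'}=2$. No third member has the same root up to sign. Indeed, a triple with all entries $2$ has $\bil{e_2-e_1}{e_3-e_2}=1$, whereas $\bil\N\N=0$. By lemma \ref{double}, all pairs in $e,e',h$ are rigid when $h$ is joined to $e$. Applying lemma \ref{spread} along shortest paths, we see that
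\begin{equation}\label{frozen}
\text{every pair containing $e$ or $e'$ is rigid.}
\end{equation}

We can move $e,e'$ together across a neighbour $g$ in two ways. Altering $e$ and $e'$ reflects their common root in the root of $g$. Altering $g$ adds to it a multiple of $e-e'$ and changes no root. By \eqref{frozen}, neither move changes the entries of $S+\epsilon X$ between the remaining $n-2$ members.

Let $g,h$ be two of the remaining members, with $g$ before $h$. Reflecting successively along a shortest path, we arrange that $e$ is joined to $g$. Then we bring the four members to the order $(e,e',g,h)$ and move $e,e'$ across $g$ by altering them. The new entry between $e$ and $h$ is $\bil eh-\bil eg\bil gh$. Property \eqref{frozen} holds before and after this move, so the pair $g,h$ is rigid.
\end{proof}

\begin{proof}[Proof of theorem \ref{core}(2)]
If $S(z)$ is not constant, write $S(z)=\bar S+Xz^\kappa+\cdots$ with $X\neq0$. Then $X\in\F$ for $p=e^{\pi\ii\kappa}$. By proposition \ref{first}, $\kappa$ is an odd integer and $X$ has the form \eqref{gauge}. The rescaling $d_i=\exp(-a_iz^\kappa)$ removes this term. We repeat the argument. The product of the rescalings converges in $R$.
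\end{proof}

\section{The Stokes matrix at infinity}

In this section we attach a finite exceptional sequence to an algebraic solution, and show that it determines the solution up to equivalence.

\subsection{Construction}

Near a generic point of the hyperplane at infinity, an algebraic solution has a convergent Puiseux expansion in homogeneous algebraic functions. We fix one such branch and let $b_{ij}-1$ be the top degree of $\gamma_{ij}$. Equations \eqref{DE} give $b_{ik}+b_{kj}\leq b_{ij}$ for distinct indices. If $b_{12}>0$, the inequalities $b_{12}+b_{2k}\leq b_{1k}$ and $b_{12}+b_{1k}\leq b_{2k}$ force $\gamma_{1k}=\gamma_{2k}=0$ for all $k>2$. So after splitting off summands of dimension two, we have
\begin{equation}\label{decay}
\Gamma=\sum_{k\geq0}\Gamma_k,\qquad \deg\Gamma_k=-1-k/N .
\end{equation}
We assume \eqref{decay} for all solutions in this section. The term $\Gamma_0$ is a homogeneous algebraic solution. There is a Zariski open cone $\Omega$, invariant under permutations and avoiding the diagonals, over which the expansion \eqref{decay} continues with finitely many branches and converges locally uniformly near infinity.

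Take $v\in\Omega$ with distinct $\operatorname{Im}v_i$, and number the indices so that these increase. Put $V=\mathrm{diag}(v_i)$. On the line $u=\xi v/z$, the system \eqref{Lax} becomes
\begin{equation}\label{ray}
\frac{dy}{d\xi}=\Big(V+\frac{[Q,V]}{\xi}\Big)y,\qquad Q=\sum_{k\geq0}(z/\xi)^{k/N}\Gamma_k(v).
\end{equation}
The substitution $y=(1+Q/\xi)\tilde y$ changes the coefficient to $V+O(\xi^{-2})$, uniformly for $|\xi|\geq C(1+|z|)$ with $C$ large. The usual integral equations \cite[Chapters 3 and 5]{CL} give a fundamental solution
\begin{equation}\label{asym}
Y=\big(1+O(1/\xi)\big)e^{\xi V},\qquad |\arg\xi|\leq\pi/2,\quad |\xi|\geq C(1+|z|).
\end{equation}
The constants do not depend on $z$, and $Y$ is holomorphic in $v$ and in $z^{1/N}$, including at $z=0$.

For $i\neq j$, the function $e^{\xi(v_i-v_j)}$ decays exponentially on one of the two boundary rays. Hence a solution of \eqref{ray} which is $O(|\xi|^a|e^{\xi v_i}|)$ in the half plane, for some $a$, is a multiple of the column $y_i$ of $Y$. In particular $Y$ is unique. It also solves the whole system \eqref{Lax}. Indeed, by flatness and the last remark, $(d-z\,dU-\omega)Y$ is $Y$ times a diagonal matrix independent of $\xi$. This matrix vanishes by \eqref{asym}, since $\omega$ has zero diagonal.

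We regard $y_i$ as a function of $u$ and of $z$ on the universal cover of $\C^*$. Since $\omega$ is skew symmetric, the pairing of solutions
\[
\bil y{y'}(z)=y(u,e^{\pi\ii}z)^t\,y'(u,z)
\]
does not depend on $u$. The Gram matrix $S(z)$ of $(y_1,\dots,y_n)$ is the \emph{Stokes matrix at infinity}.

\begin{proposition}\label{stokes}
The sequence $(y_1,\dots,y_n)$ is exceptional and finite. The entries of $S$ are entire functions of $z^{1/N}$ and are $O(e^{C'|z|})$. The matrix $\bar S$ is the Stokes matrix of $\Gamma_0$. A translation of $u$ by a vector $a$ gives the rescaling $d_i=e^{-za_i}$.
\end{proposition}
\begin{proof}
Evaluate the pairing on the ray $\arg\xi=-\pi/2$, where \eqref{asym} applies to both factors. We get $s_{ij}=(\delta_{ij}+o(1))e^{\xi(v_j-v_i)}$, so the sequence is exceptional. Taking $|\xi|=C(1+|z|)$ gives the bound. At $z=0$, equation \eqref{ray} is that of $\Gamma_0$. The statement on translations follows from the uniqueness of $Y$.

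Now move $v$ in $\Omega$. The solution $Y$ continues analytically until two of the numbers $\operatorname{Im}v_i$ cross. At a generic crossing, the solutions coming from the two sides have the same asymptotics in the open half plane. So only one column changes: that of the crossing point with the larger real part gains a multiple of the column of the other. The new sequence is exceptional in the new order. Hence the change is one of the mutations \eqref{mut}, according to the direction of the crossing.

Every braid is represented by a path in $\Omega$ from $v$ to a permutation of $v$. The Gram matrix at the end depends only on the end point and on the branch of \eqref{decay} there. So there are finitely many such matrices.
\end{proof}

\subsection{Reconstruction and splitting}

\begin{lemma}\label{diag}
Let $B$ be a polynomial in $z^{-1}$ which maps solutions of \eqref{Lax} for $\Gamma$ to those for $\Gamma'$. Then $BY=Y'D(z)$ with $D$ diagonal.
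\end{lemma}
\begin{proof}
The coefficients satisfy $dB_k=[dU,B_{k+1}]+\omega'B_k-B_k\omega$. By \eqref{decay} and descending induction, they have polynomial growth along the line. So $By_i$ is a multiple of $y_i'$.
\end{proof}

\begin{proposition}\label{same}
Two algebraic solutions with the same Stokes matrix are related by a dressing.
\end{proposition}
\begin{proof}
Put $T=Y'Y^{-1}$. The equality of the Gram matrices says that $T(e^{\pi\ii}z)^tT(z)=1$. It follows that $T$ is single valued in $z$. Fix $u=\rho v$ with $\rho>2C$, so that $\xi=\rho z$, and let $\operatorname{Re}z\geq0$. As $z\to\infty$ we have $T=1+O(1/z)$ by \eqref{asym}.

For small $z$, the matrices $Y^{\pm1}$ and $Y'^{\pm1}$ are bounded at $|\xi|=2C$. Between $|\xi|=\rho|z|$ and $|\xi|=2C$, the coefficient of \eqref{ray} is $O(1/|\xi|)$. By Gronwall's inequality, $T^{\pm1}$ grows at most like a power of $1/|z|$. The identity above carries both estimates to $\operatorname{Re}z\leq0$. So $T$ has the form \eqref{dress}.
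\end{proof}

\begin{proposition}\label{split}
Let $I\sqcup J$ be a partition of the indices and let $P$ be the coordinate projector for $I$. The following are equivalent.
\begin{enumerate}
\item The entries of $S$ between $I$ and $J$ vanish.
\item There is a projector $A=P+A_1z^{-1}+\dots+A_mz^{-m}$ which preserves the solutions of \eqref{Lax}.
\item A dressing takes $\Gamma$ to a solution which is block diagonal for $I\sqcup J$.
\end{enumerate}
These conditions do not depend on the branch of $\Gamma$. When they hold, the dressing in (3) can be chosen algebraic.
\end{proposition}
\begin{proof}
If (1) holds, then $A=YPY^{-1}$ satisfies $A(e^{\pi\ii}z)^t=A(z)$, and the estimates of the last proof give (2). If (3) holds, take $A=T^{-1}PT$.

Assume (2). The equation $[dU,A_{k+1}]=dA_k-[\omega,A_k]$ determines the off-diagonal part of $A_{k+1}$, and $A^2=A$ determines its diagonal. So $A$ is unique and its coefficients are differential polynomials in $\Gamma$. In particular they are algebraic, and (2) is independent of the branch. Uniqueness gives $A(-z)^t=A(z)$. By lemma \ref{diag} and the limit $z\to\infty$, we have $AY=YP$. Hence $PS=SP$, which is (1).

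It remains to deduce (3). Let $K$ be the algebraic closure of $\C(u)$, and let $E_i$ be the diagonal matrix units. On $M=K[z,z^{-1}]^n$ consider the commuting operators $\nabla_i=\partial_i-zE_i-[\Gamma,E_i]$ and the flat pairing $(a|b)=a(-z)^tb(z)$. A $K[z]$-lattice in $M$ is \emph{integral} if the pairing on it is polynomial in $z$, and $\vee$ denotes the dual lattice. Put
\[
L=K[z]^n,\qquad L_1=(L\cap\operatorname{im}A)\oplus(L\cap\ker A).
\]
Then $L_1^\vee=AL\oplus(1-A)L$, and both summands of $L_1^\vee/L_1$ are isomorphic to $L/L_1$.

\emph{Step 1. Every simple subquotient $D$ of $L/L_1$ has a flat basis.} Filter $AL$ by the degree in $z$. The leading coefficients of its elements lie in $K^I$. For $j\in J$, the operator $\nabla_j$ preserves the filtration and acts on leading coefficients as $\partial_j$. So for these operators $L/L_1$ is an iterated extension of trivial modules. The vectors of $D$ which they annihilate therefore span a nonzero submodule, which must be $D$. Thus $D$ has a basis which is flat in the directions $J$. By symmetry it has a basis which is flat in the directions $I$. In the first basis the connection matrices depend only on the $u_i$, $i\in I$. Substituting generic constants for the $u_j$, $j\in J$, in the transition matrix gives a flat basis.

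\emph{Step 2. There is a self-dual lattice stable under $A$ and the $\nabla_i$.} Let $L'\supseteq L_1$ be maximal among the stable integral lattices. Let $k$ be minimal with $z^kL'^\vee\subseteq L'$. If $k\geq2$, then $L'+z^{k-1}L'^\vee$ is a larger such lattice. If $k=1$, step 1 gives a vector $a\in L'^\vee\setminus L'$, lying in $\operatorname{im}A$ or $\ker A$, which is flat modulo $L'$. The function $(a|a)$ is even and has at most a simple pole at $0$, so it is polynomial. Then $L'+Ka$ is again a larger such lattice. Hence $L'=L'^\vee$.

\emph{Step 3. The lattice $L'$ defines a dressing.} Glue $L'$ and $K[z^{-1}]^n$ to a vector bundle on the projective line over $K$. It has degree zero by self-duality. Suppose $a\in L'$ has leading term $a_0z^{-k}$ at infinity, with $k\geq1$, and let the $i$th component of $a_0$ be nonzero. Then $(a|\nabla_i^{2k-1}a)$ has a nonzero leading term of degree $-1$, contrary to integrality. So no nonzero section vanishes at infinity, and the bundle is trivial.

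Thus $L'$ has a basis matrix $T^{-1}=1+O(1/z)$. Its Gram matrix is polynomial in $z$ and tends to $1$, so $T$ has the form \eqref{dress}. In this basis the connection is polynomial in $z$, so it has the form \eqref{Lax} with $\Gamma'-\Gamma$ the off-diagonal part of the symmetric matrix $T_1$. The matrix of $A$ is polynomial in $z$ and tends to $P$, so it equals $P$. Hence $\Gamma'$ is block diagonal.
\end{proof}

\begin{proposition}\label{genus}
If $n\geq3$ and $\bar S$ is connected, then its root sequence has genus zero.
\end{proposition}
\begin{proof}
We may replace $\Gamma$ by $\Gamma_0$. Let $d,d'$ be null differences. Represent the braids of lemma \ref{radical} by loops in $\Omega$, and take powers along which $\Gamma$ is single valued. Let $M(z),M'(z)$ be the monodromy matrices of \eqref{Lax} along these loops. They are entire in $z$. For $z\neq0$ they are given in the basis $Y$ by $A_d^k$ and $A_{d'}^{k'}$, with $kk'\neq0$.

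So $M(0)-1$ is nilpotent of rank at most one. Also $M(0)$ is orthogonal. An orthogonal group contains no nontrivial transvections, so $M(0)=M'(0)=1$. On the other hand, for $z\neq0$,
\[
\operatorname{tr}M(z)M'(z)=n-16kk'\bil d{d'}^2 .
\]
Hence $\bil d{d'}=0$, and lemma \ref{radical} applies.
\end{proof}

\section{Algebraic Frobenius manifolds}

\subsection{General construction}

We use an equivariant version of Dubrovin's construction on Hurwitz spaces \cite[Lecture 5]{D1}; see also \cite{KK}. Let $\alpha$ be a root sequence of genus zero and let $E$ be the complexified reflection representation. For $u$ with increasing $\operatorname{Im}u_j$, take a base point far to the left in the $\lambda$-plane and join it to the $u_j$ along the horizontal rays. Let $C_u$ be the $W$-cover of the projective line with monodromy $\rho_j$ around $u_j$.

The space $(H^1(C_u,\C)\otimes E)^W$ has dimension $n+(r-f)-2r=0$, by the Euler characteristic formula. Hence an equivariant $E$-valued meromorphic differential is determined by its principal parts. Any equivariant principal parts without residues occur, and the resulting differential is exact. We view these differentials as having values in a local system on the $\lambda$-plane, and $\alpha_j$ as a flat section along the $j$th ray.

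Let $b_i\,d\lambda$ have the single principal part $\alpha_i(\lambda-u_i)^{-3/2}d\lambda$. For $j\neq i$, define $\gamma_{ij}$ by writing the component of $b_i$ along $\alpha_j$ near $u_j$ as
\[
\alpha_j\big(2\gamma_{ij}(\lambda-u_j)^{-1/2}+O((\lambda-u_j)^{1/2})\big),
\]
and put $\Gamma_\alpha=(\gamma_{ij})$.

\begin{proposition}\label{hurwitz}
$\Gamma_\alpha$ is a homogeneous algebraic solution. It is holomorphic on the universal cover of the complement of the diagonals. Its Stokes matrix has the entries $s_{ij}=(\alpha_i,\alpha_j)$, $i<j$.
\end{proposition}
\begin{proof}
The curves $C_u$ form an algebraic family over a finite unramified cover of this complement. So uniqueness of $b_i$ shows that $\Gamma_\alpha$ is algebraic, holomorphic there, homogeneous and invariant under simultaneous translation. Comparing principal parts gives
\begin{equation}\label{rauch}
\partial_kb_i=\gamma_{ik}b_k\quad(k\neq i),\qquad \Big(\partial_\lambda+\sum_k\partial_k\Big)b_i=0 .
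\end{equation}
Hence $\partial_k\gamma_{ij}=\gamma_{ik}\gamma_{kj}$. Write $b_i\,d\lambda=d\phi_i$ with $\phi_i$ equivariant. The rational differential $(\phi_i,b_j)d\lambda$ has residue $-8\gamma_{ji}$ at $u_i$, residue $8\gamma_{ij}$ at $u_j$, and no other residues. So $\gamma_{ij}=\gamma_{ji}$.

Consider the vectors $y_j$ with components
\[
(y_j)_i=\mathrm{const}\cdot z^{-1/2}\int_{u_j-\infty}^{u_j}e^{z\lambda}(b_i,\alpha_j)\,d\lambda ,
\]
where the finite part is taken at $u_j$. They solve \eqref{Lax} by \eqref{rauch}, and they depend only on $zu$. By Watson's lemma they satisfy \eqref{asym} for a suitable constant; near the boundary of the half plane we tilt the rays slightly.

When $u_k$ crosses the $j$th ray, the root $\alpha_j$ is replaced by $\alpha_j-(\alpha_j,\alpha_k)\alpha_k$. Deforming the contour shows that $y_j$ is replaced by $y_j-(\alpha_j,\alpha_k)y_k$. Comparison with \eqref{mut} gives the stated entry for neighbours in every sequence of the orbit, and hence for all pairs.
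\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
The first statement follows by induction from the beginning of section 4 and proposition \ref{split}.

Let $\Gamma$ be irreducible and algebraic, with $n\geq5$. Then it has the form \eqref{decay}, and $S(z)$ is finite and connected. By theorem \ref{core} and proposition \ref{genus}, $\bar S$ comes from a root sequence $\alpha$ of genus zero, and $s_{ij}=(d_j/d_i)\bar s_{ij}$ for a formal rescaling with $\bar d_i=1$.

If $\bar s_{ij}\neq0$, the ratio $g=d_j/d_i$ is entire in $z^{1/N}$ and satisfies $g\tau(g)=1$. So it is an entire function of $z$ without zeros. It has exponential type, hence $g=e^{cz}$ for a constant $c$. By connectedness we may take $d_i=e^{za_i}$. After a translation the Stokes matrix is therefore $\bar S$. By propositions \ref{same} and \ref{hurwitz}, $\Gamma$ is equivalent to $\Gamma_\alpha$.

Conversely, each $\Gamma_\alpha$ is irreducible by proposition \ref{split}. Hurwitz moves of $\alpha$ correspond to analytic continuation and permutations, and changes of signs correspond to constant dressings. Suppose $\Gamma_\alpha$ and $\Gamma_{\alpha'}$ are equivalent. By lemma \ref{diag}, after Hurwitz moves their Stokes matrices are related by factors $d_j/d_i$ with $d_i\tau(d_i)=1$. Both matrices are constant and connected, so these factors are signs. Thus $\alpha$ and $\alpha'$ are the same root sequence.
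\end{proof}

\begin{proof}[Proof of theorem \ref{prim}]
If $\Theta_0$ is algebraic, so is $\Gamma$. By lemma \ref{rational}, the existence of an algebraic deformed flat frame depends only on the equivalence class. We show that $\Gamma_\alpha$ has one if and only if $n=r$.

Suppose it has one. We have $d(\Theta_0^{-1}\Theta_{k+1})=\Theta_0^{-1}dU\,\Theta_k$. An algebraic primitive of a differential over a function field lies in that field, as one sees by taking traces. So all $\Theta_k$ lie in one finite extension of $\C(u)$, and \eqref{Lax} has trivial monodromy on a finite cover. This excludes the transvections in the proof of proposition \ref{genus}. Hence $\N=0$ and $n=r$.

Suppose $n=r$, so that $f=0$. Near $\lambda=\infty$ there is a basis of flat sections $v$ such that $v\lambda^a$ is single valued for some $a=a(v)\in(0,1)$. For $k\geq0$, let $\varphi_k\,d\lambda$ be the differential whose only principal part is that of
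\[
\frac{v\,\lambda^{a+k-1}d\lambda}{a(a+1)\cdots(a+k-1)} .
\]
Let $2\psi_j^{(k)}\alpha_j(\lambda-u_j)^{-1/2}$ be the singular term of $\varphi_k$ at $u_j$. Comparing principal parts gives
\[
\partial_j\varphi_k=\psi^{(k)}_jb_j,\qquad \Big(\partial_\lambda+\sum_j\partial_j\Big)\varphi_k=\varphi_{k-1},\qquad \varphi_{-1}=0 .
\]
So $\sum\psi^{(k)}z^k$ solves \eqref{Lax} and has algebraic coefficients. The $n$ vectors $\psi^{(0)}$ are independent. Otherwise a nonzero combination of the $\varphi_0$ would be a holomorphic function on $C_u$ vanishing over infinity.

Root sequences with $n=r$ have genus zero by lemma \ref{radical}, and they are the factorizations of primitive elements into $r$ generating reflections. For a given primitive element these factorizations form one Hurwitz orbit \cite[Theorem 1.1]{BGRW}. Finite irreducible Coxeter groups of rank at least five are Weyl groups. This gives the bijection. Finally, the flat coordinates and the potential are polynomials in the entries of $\Theta_0,\dots,\Theta_3$ for a suitably normalized frame \cite[Lecture 2]{D2}, so they are algebraic.
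\end{proof}

\subsection{Examples}

\subsubsection{Primitive conjugacy classes}

Let $w$ be primitive with eigenvalues $e^{2\pi\ii a_j}$, where $0<a_1\leq\dots\leq a_n<1$. The vectors $\psi^{(0)}$ above have degrees $a_j-\frac12$. Taking the first as $\psi$ gives an algebraic Frobenius manifold with an Euler vector field, of charge $1-2a_1$ and degrees $a_1+a_j$. For a regular class of a Weyl group these are the charge and degrees obtained in \cite{Din}. Regularity is not needed here.

\subsubsection{A nodal cubic}

Our last examples are suggested by Givental's description of $H_3$ by the cuspidal cubic \cite{Giv}. We use instead the nodal cubic
\[
y^2=x^3-3x+2,\qquad x=t^2-2,\quad y=t^3-3t,
\]
on which $\int y\,dx=\frac25t^5-2t^3$. Let $P=\frac13ax^3+\frac12bx^2+cx+e$, where $a=0$ if $n=3$ and $a$ is a variable if $n=4$. The curve $y=-P'(x)$ meets the cubic in $n$ points $t_i$. Their abscissas $x_i$ are the roots of $H=P'^2-x^3+3x-2$. Put
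\[
u_i=P(x_i)+\tfrac25t_i^5-2t_i^3,\qquad \eta=\mu\sum_i\frac{du_i^2}{H'(x_i)},
\]
with $\mu=1$ for $n=3$ and $\mu=a^{4/3}$ for $n=4$.

\begin{proof}[Proof of theorem \ref{sharp}]
We have $du_i=(dP)(x_i)$, where $d$ acts on the coefficients. So the $u_i$ are local coordinates and $\sum\partial_i=\partial_e$. The metric does not depend on $e$, and the form $\eta(\partial_e,\cdot)$ is a multiple of $db$ or of $a^{-2/3}da$, hence closed. The sum defining $\eta/\mu$ is the coefficient of $x^{-1}$ in the expansion of $(dP)^2/H$ at infinity. For $n=3$ this gives the flat metric
\[
-\eta=\Big(d\big(c+\tfrac18b^3\big)\Big)^2+db\;d\Big(e+\tfrac14b^2c+\tfrac7{320}b^5+\tfrac34b\Big).
\]
For $n=4$ put $a=s^3$, $b=s^2B$ and
\[
C=c+\frac b{4a^2}-\frac{b^2}{4a},\qquad
D=\frac{2e}3-\frac{b^3}{36a^2}+\frac b{6a^4}+\frac{2C}{3a^2}-\frac{2bC}{3a}-\frac1{45a^5}+\frac1{3a}.
\]
Then
\[
\eta=3\,ds\,dD+dB\,dC+(4Bs^{-11}+8Cs^{-7})\,ds^2 .
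\]
This is flat: it differs from $d(B-\frac4{15}s^{-5})\,d(C-\frac2{45}s^{-9})$ by $ds$ times an exact form. In both cases $\eta$ is a flat Egorov metric. So its rotation coefficients form an algebraic solution $\Gamma$, and $\psi_i=(\mu/H'(x_i))^{1/2}$ solves \eqref{Lax} at $z=0$.

The space of these configurations is parametrized by $(t_1,\dots,t_{n-1},e)$, so it is irreducible. Hence analytic continuation realizes all permutations of the indices. In particular no summand of dimension two splits off, and \eqref{decay} holds. By proposition \ref{split}, the partition into components of $S$ is invariant under all permutations. So either $\Gamma$ is irreducible, or $S=1$ and $\Gamma$ is equivalent to $0$.

An irreducible homogeneous algebraic solution with $n\geq3$ is equivalent to some $\Gamma_\alpha$, by theorem \ref{const} and propositions \ref{genus} and \ref{same}. It therefore suffices to show that $\Gamma$ is equivalent neither to $0$ nor to any $\Gamma_\alpha$. If it were, lemma \ref{rational} would show that $\psi$ is meromorphic on the universal cover of the complement of the translated diagonals. Then $\psi$ could branch along at most one hyperplane of the form $u_1-u_2=\mathrm{const}$.

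Put $h=P'(1)$. When $h=0$ the curve passes through the node, so we may take $t_1=-t_2=\pm\sqrt3$. Then $u_1-u_2=\mp24\sqrt3/5$. At a generic such point, $x_1-x_2$ and $H'(x_1)$ vanish to first order in $h$, and $u_1-u_2\pm24\sqrt3/5$ vanishes to second order. So $\psi_1^2$ has order $-\frac12$ along each of two distinct parallel hyperplanes, a contradiction.
\end{proof}

\section{Conclusions and remarks}

In dimension at least five, the Euler vector field can be dropped from the classification of irreducible algebraic solutions: it reappears after a translation and a dressing. By lemma \ref{rational}, each such solution is obtained by rational operations from the deformed flat frame of some $\Gamma_\alpha$.

We have not classified the irreducible algebraic solutions of dimensions three and four. Propositions \ref{stokes} and \ref{same} hold there too, so these solutions are determined by finite orbits of matrices $S(z)$. Theorem \ref{sharp} shows that such orbits need not be rescalings of constant ones.

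Our hypothesis is that the rotation coefficients are algebraic in the canonical coordinates. With an Euler vector field this follows from algebraicity of the potential, because the $u_i$ are the eigenvalues of multiplication by that field. Without one, the $u_i$ are in general abelian integrals. For instance, the polynomial potentials of Ferguson and Strachan \cite{FS} have logarithmic canonical coordinates, and they are not covered by our theorems.

\end{document}
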